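# The tunneling law for generic magnetic double wells

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B>0$ be an even magnetic field on $\mathbb R^2$ with two non-degenerate wells. For almost every such field of class $C^k$, $k\ge3$, we prove that the gap between the two lowest eigenvalues of $(-ih\nabla-A)^2$ equals
$$\exp\Big(-(S+o(1))\sqrt{h^{-1}\log h^{-1}}\Big)$$
outside a very thin set of $h$. Here $S$ is the distance between the wells in the metric $\frac k2B\,|dx|^2$. The upper bound holds for every field. For Baire-generic fields of class $C^k$ or $C^\infty$, the two eigenvalues cross infinitely often. If instead $B$ is analytic near the wells, we prove that the true eigenfunctions have the WKB form constructed formally by Bonthonneau and Raymond.

## 1. Introduction

For $3\le k\le\infty$, let $X^k$ be the space of even real functions on $\mathbb R^2$ with bounded continuous derivatives up to order $k$. Let $\mathcal D^k\subset X^k$ be the open set of *double wells*. These are the fields $B$ such that $b_0=\inf B$ is positive, is attained at exactly two points $\pm p$, both non-degenerate minima, and satisfies $b_0<\liminf_{|x|\to\infty}B$.

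Choose an odd potential $A\in C^k$ with $\operatorname{curl}A=B$, and set
$$\Pi=-ih\nabla-A,\qquad P=\Pi\cdot\Pi,\qquad L=\log(1/h),\qquad \Lambda=\sqrt{L/h}.$$
The operator $P$ commutes with $v\mapsto\check v=v(-\,\cdot)$. Let $\lambda_+$ and $\lambda_-$ be the bottoms of its spectrum on even and odd functions. For small $h$ these are the two lowest eigenvalues. The tunneling problem is to find the size of
$$\mathfrak s_h(B)=\lambda_+-\lambda_- .$$

### Previous results

For electric double wells, Simon [Si] and Helffer–Sjöstrand [HS1] proved that the gap is $e^{-(S+o(1))/h}$, with $S$ an Agmon distance. The purely magnetic problem goes back to Helffer–Mohamed [HM, Remark 3.4], who expected the order $e^{-C/\sqrt h}$ (see the account in [FGMR]). To my knowledge, the best results are the following.

* For general smooth fields, Agmon estimates give the upper bound $e^{-c/\sqrt h}$ (see [GRV, §1.4]). No lower bound was known.
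* For analytic fields, Bonthonneau–Raymond [BR] constructed formal WKB solutions as a first step towards tunneling. In [GRV], decay on the scale $1/h$ with a non-optimal weight is proved for fields holomorphic in a strip around all of $\mathbb R^2$. Whether the WKB solutions approximate the eigenfunctions with the true weight was left open [FGMR, §1.5], except for radial wells (see [FMR]).
* Fournais–Morin–Raymond [FMR] found the gap, of size $e^{-S/h}$, for radial wells in a constant field. Fournais, Guedes Bonthonneau, Morin and Raymond [FGMR] proved a formula $c_0h^{3/2}e^{-S/h}$ without radiality. They assume two reflection symmetries, holomorphy in a strip in one variable, mild variation, and a complex level curve joining the wells.
* For *electric* wells in a constant field, lower bounds outside sets of density zero are proved in [FSW, FKSW]. One potential with infinitely many crossings is constructed in [BFG+].

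### New results

For finite $k$ and $B\in\mathcal D^k$, define
$$S(B)=\inf_\gamma\int_\gamma\sqrt{\tfrac k2B(x)}\;|dx|,$$
where $\gamma$ runs over the paths from $p$ to $-p$.

To define "almost every", fix $0\le\psi\in C_c^\infty(D(0,1))$ with $\int\psi=1$. Put $\Psi_1=(\psi,0)$, $\Psi_2=(0,\psi)$ and $\Psi_3=(-\partial_2\psi,\partial_1\psi)$. An *index of level $j\ge1$* is a triple $\nu=(j,x_\nu,i)$ with $x_\nu\in2^{-j}\mathbb Z^2$, $|x_\nu|\le j$ and $i\in\{1,2,3\}$. Set
$$a_\nu(x)=j^{-2}2^{-(k+1)j}\big[\Psi_i(2^j(x-x_\nu))-\Psi_i(2^j(-x-x_\nu))\big],\qquad \beta_\omega=\sum_\nu\omega_\nu\operatorname{curl}a_\nu,$$
where the $\omega_\nu$ are independent and uniform in $[-1,1]$. The terms of level $j$ have total $C^k$ norm $O(j^{-2})$. So the law of $\beta_\omega$ is a compactly supported probability measure on $X^k$.

**Theorem 1 (tunneling law).** *Let $3\le k<\infty$.*

*(a) For every $B\in\mathcal D^k$, we have $|\mathfrak s_h(B)|\le e^{-(S(B)-o(1))\Lambda}$ as $h\to0$.*

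*(b) Fix any $B_1\in X^k$. For almost every $\omega$ such that $B=B_1+\beta_\omega\in\mathcal D^k$, there is a set $\mathcal N\subset(0,1)$ with $|\mathcal N\cap(0,h)|=O(h^\infty)$ such that*
$$\lim_{h\to0,\ h\notin\mathcal N}\ \sqrt{\frac h{\log(1/h)}}\ \log|\mathfrak s_h(B)|=-S(B).$$
*Almost surely, the same limit holds along $h=1/n$.*

Part (b) says that the law holds for almost every field in $\mathcal D^k$ in the sense of prevalence [HSY]. The next theorem shows that exceptional values of $h$ do occur.

**Theorem 2 (crossings, and smooth fields).** *Let $3\le k\le\infty$, and let $f(h)\to\infty$ arbitrarily slowly as $h\to0$. For a residual set of $B\in\mathcal D^k$:*

*(a) $\mathfrak s_h(B)$ changes sign infinitely often as $h\to0$, and the ground state is degenerate along a sequence $h_n\to0$.*

*(b) If $k<\infty$, then $\limsup_{h\to0}\Lambda^{-1}\log|\mathfrak s_h(B)|=-S(B)$. If $k=\infty$, then $|\mathfrak s_h(B)|\ge e^{-f(h)\Lambda}$ along a sequence $h\to0$.*

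By Theorem 1(a), every smooth field has gap $O(e^{-N\Lambda})$ for all $N$. Theorem 2(b) shows that this is optimal. Thus the power $h^{-1/2}$ expected by Helffer and Mohamed is generically right up to a logarithmic correction, and gaps of size $e^{-c/h}$ are exceptional. Analyticity near the wells alone produces this exceptional behavior.

**Theorem 3 (the eigenfunctions are WKB states).** *Let $B\in\mathcal D^3$ be analytic near $p$. Fix $\ell\ge0$, and let $u_\ell$ be the $\ell$-th normalized eigenfunction in either parity sector. Use the gauge and the phase $\mathcal S$ of [BR], recalled in Section 8. On a fixed neighborhood of $p$ there are analytic amplitudes $a_n$, with $a_0\not\equiv0$ and $|a_n|\le C^{n+1}n!$, such that*
$$u_\ell=C_h\,e^{-\mathcal S/h}\Big(\sum_{n\le c/h}a_nh^n+O(e^{-c'/h})\Big),\qquad h^C\le|C_h|\le h^{-C},$$
*for some $c,c'>0$. Moreover $\mathfrak s_h(B)=O(e^{-c'/h})$. The expansion also holds for a single well, without symmetry.*

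We do not obtain a prefactor in Theorem 1, nor the best constant $c'$ in Theorem 3.

### The mechanism

A jump of length $s$ across the field costs a factor $e^{-Bs^2/4h}$. Scattering on a $C^k$ irregularity of size $\sqrt h$ costs $h^{k/2}$. The least cost per unit length is
$$\min_s\ \frac1s\Big(\frac{Bs^2}{4h}+\frac k2L\Big)=\sqrt{\tfrac k2B}\;\Lambda .$$
This picture of sub-barrier scattering comes from the physics of disordered systems [SE]. Christ [Ch] found the scale $\Lambda$ for Bergman kernels of smooth metrics, and our upper bound is in the spirit of his work.

The main task is to exclude cancellations along about $h^{-1/2}$ jumps without losing the constant. We do not sum over paths. We show that, with overwhelming probability, the one-well state cannot drop too much over a single jump. A maximum principle argument then carries this information across the barrier (Section 5). Finally we compare the densities and currents of the even and odd states (Section 6).

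## 2. Conventions and the low spectrum

In Sections 2–6, $k$ is finite and $\kappa=k/2$. We fix $B^0\in\mathcal D^k$ with wells $\pm p^0$. Let $d$ be the distance of the metric $\kappa B^0|dx|^2$, and let $S=d(p^0,-p^0)$.

We let $h\to0$ along a sequence. The field $B$ may depend on $h$, subject only to $B\to B^0$ in $X^k$. The symbols $b_0$ and $p$ refer to $B$, with $p\to p^0$. Since the sequence is arbitrary, all estimates are uniform over families of fields that converge uniformly to $B^0$.

Fix $0<\delta<S/200$. Fix a smooth $V\ge0$ supported in $\{d(\cdot,-p^0)<\delta/2\}$, with $V(-p^0)>0$. The one-well operator is $P^V=P+hV$. With $\varrho(x)=\min(1,|x-p|)$, we have
$$B+V-b_0\asymp\varrho^2,\qquad|\nabla B|+|\nabla V|\le C\varrho .$$

Write $x^\perp=(-x_2,x_1)$. The *radial gauge at $x_0$* is
$$A(x)=(x-x_0)^\perp\int_0^1tB(x_0+t(x-x_0))\,dt.$$
"Elliptic estimates" means interior estimates in this gauge, after rescaling a disc of radius at most $\sqrt h$ to unit size. We also use the identity
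$$\|\Pi v\|^2=\|(\Pi_1+i\Pi_2)v\|^2+h\int B|v|^2.\tag{2.1}$$

Let $\alpha_1,\alpha_2$ be the eigenvalues of $\frac12\operatorname{Hess}B^0(p^0)$, and put
$$E_\ell=\big(2\ell\sqrt{\alpha_1\alpha_2}+\tfrac12(\sqrt{\alpha_1}+\sqrt{\alpha_2})^2\big)/B^0(p^0).$$
We use the following theorem of Helffer and Kordyukov [HK, Theorem 1.2]. For the field $B^0(p^0)+\alpha_1x_1^2+\alpha_2x_2^2$ on a disc centered at $0$, the Dirichlet eigenvalues are $hB^0(p^0)+h^2E_\ell+o(h^2)$, for $\ell=0,1,\dots$

**Lemma 2.1.** *For fixed $\ell$, the $\ell$-th eigenvalue of $P^V$, and of $P$ in each parity sector, is $hb_0+h^2E_\ell+o(h^2)$.*

*Proof.* By (2.1), the essential spectrum lies above $h(b_0+c)$. Let $v$ be a normalized eigenfunction with eigenvalue at most $hb_0+Ch^2$. Let $r$ be the minimum of $1$ and the distance to the well or wells. Agmon's identity with weight $e^{cr^2/\sqrt h}$, together with (2.1), gives for small $c$
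$$\int r^2e^{2cr^2/\sqrt h}|v|^2\le Ch,\qquad\text{hence}\qquad\|r^nv\|\le C_nh^{(n+1)/4}\quad(n\ge1).\tag{2.2}$$

Multiply the model field by $b_0/B^0(p^0)=1+o(1)$, which amounts to rescaling $h$. Its eigenfunctions also satisfy (2.2). In coordinates centered at the well, the two fields differ by $o(1)r^2+O(r^3)$, and their radial gauges differ by $o(1)r^3+O(r^4)$.

Cut off the first $\ell+1$ eigenfunctions of either operator near the well. On their span, the form (2.1) minus $hb_0\|v\|^2$ is a sum of two nonnegative terms of size $O(h^2)$. By (2.2), changing the field changes it by $o(h^2)$. Now apply the min-max principle in both directions. ∎

Let $\mu$ and $u$ be the lowest eigenvalue and a normalized ground state of $P^V$. Elliptic estimates give $|u|\le h^{-C}$.

For real $\lambda=\mu+o(h^2)$, let $\mathcal R(\lambda)$ be $(P^V-\lambda)^{-1}$ on $u^\perp$, and $0$ on $u$. Put $Q=P^V-hb_0+h^2$. Lemma 2.1 gives $0\le\mathcal R(\lambda)\le CQ^{-1}$, and (2.1) gives $Q\ge ch\varrho^2$. Hence
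$$\|\varrho\,\mathcal R(\lambda)\,\varrho\|\le C/h.\tag{2.3}$$

## 3. A Gaussian parametrix and the upper bound

Let $\lambda=hb_0+O(h^2)$ be real. Fix $x_0$ and put $b=B(x_0)$. Use the radial gauge at $x_0$ and the variable $y=\sqrt{b/h}\,(x-x_0)$. Set $H=(hb)^{-1}(P^V-\lambda)$, and let $\delta_0$ be the Dirac mass at $y=0$.

**Lemma 3.1.** *Suppose $\varrho=\varrho(x_0)\ge ch^{2/5}$. There are functions $G$ and $\mathcal E$, supported in $|y|\le L$, with $HG=\delta_0+\mathcal E$ and*
$$\|G\|_{L^1\cap L^2(dy)}\le C\varrho^{-2},\qquad|\mathcal E|\le L^C\varrho^{-2}\big(h^\kappa+\mathbf 1_{|y|\ge L-1}\big)e^{-|y|^2/4}.$$
*For $1\le|y|\le L-1$,*
$$|G|\ge L^{-C}\varrho^{-2}e^{-|y|^2/4},\qquad\nabla_yG=(-y/2+O(1))\,G .$$

*Proof.* Let $(r,\vartheta)$ be polar coordinates for $y$. Put
$$\gamma=\frac{b+V(x_0)-b_0}{2b}\asymp\varrho^2,\qquad q(y)=\frac2b\int_0^1tB\big(x_0+t\sqrt{h/b}\,y\big)\,dt.$$
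Then
$$H=H_0+i(q-1)\partial_\vartheta+\tfrac i2(\partial_\vartheta q)+\tfrac14(q^2-1)r^2+b^{-1}\big(V-V(x_0)+b_0-\lambda/h\big),$$
where $H_0=-\Delta+i\partial_\vartheta+r^2/4-1+2\gamma\ge2\gamma$.

Replace $q$ and $V$ by their Taylor polynomials of degree $k-1$. This gives $H=H_0+T+T'$, where $T$ and $T'$ both have the form $f_1\partial_\vartheta+f_0$. For $T$, the $f_i$ are polynomials of bounded degree with coefficients $O(\sqrt h\,\varrho)$. For $T'$, we have $|f_i|\le h^\kappa L^Cr$ on $r\le L$.

Integrating Mehler's kernel gives the radial solution of $H_0G_0=\delta_0$:
$$G_0=\frac1{4\pi}\int_0^\infty\frac{e^{(1-2\gamma)t-\frac{r^2}4\coth t}}{\sinh t}\,dt=\frac{e^{-r^2/4}}{4\pi}\int_0^\infty e^{-sr^2/4}s^{\gamma-1}(s+2)^{-\gamma}\,ds .$$
Thus $G_0\le C(\gamma^{-1}+\log^+(1/r))e^{-r^2/4}$. For $r\ge1$, we have $G_0\ge c\gamma^{-1}r^{-2\gamma}e^{-r^2/4}$ and $G_0'/G_0=-r/2+O(1/r)$.

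Define $G_{n+1}=-H_0^{-1}TG_n$. Each $G_n$ contains a bounded range of angular modes. We claim that for $n\ge1$,
$$|G_n|+|\nabla G_n|\le C_n\,\varrho^{-2}(\sqrt h/\varrho)^n(1+r)^{C_n}e^{-r^2/4}.\tag{3.1}$$
We argue by induction. On bounded sets, (3.1) follows from $\|H_0^{-1}\|\le C\varrho^{-2}$ and interior $W^{2,4}$ estimates. For large $r$, work on the mode $e^{im\vartheta}$. There $H_0$ acts as
$$-\partial_r^2-r^{-1}\partial_r+(m/r-r/2)^2-1+2\gamma .$$
This operator multiplies $r^Ne^{-r^2/4}$ by $(m^2-N^2)r^{-2}+N-m+2\gamma$. If $N\ge|m|+2$ and $r\ge2N+4$, that factor is at least $1$ and the potential is positive. The comparison principle, applied to real and imaginary parts with $N$ large, gives the bound on $G_n$. Interior estimates give the bound on $\nabla G_n$.

Let $G$ be $\sum_{n\le5k}G_n$ multiplied by a radial cutoff that passes from $1$ to $0$ on $[L-1,L]$. Since $\sqrt h/\varrho\le Ch^{1/10}$, all the assertions follow from (3.1). ∎

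Since $H$ is formally self-adjoint, every $v\in H^2_{\rm loc}$ satisfies
$$v(x_0)=\int(Hv)\,\overline G\,dy-\int v\,\overline{\mathcal E}\,dy.\tag{3.2}$$

**Lemma 3.2.** *Let $0\le\tau<1$ and $\varrho(x_0)\ge c$. For small $h$,*
$$|v(x_0)|\le\tfrac12\sup\big(e^{-\tau\Lambda d(\cdot,x_0)}|v|\big)+h^{-2}\sup|(P^V-\lambda)v|,\tag{3.3}$$
*where the suprema are over $D(x_0,C\sqrt hL)$. If $\tau=0$, it suffices that $\varrho(x_0)\ge ch^{2/5}$.*

*Proof.* We have $\Lambda d(x,x_0)\le(1+o(1))\sqrt{\kappa L}\,|y|$, and $\tau\sqrt{\kappa L}\,|y|-|y|^2/4\le\tau^2\kappa L$. Therefore
$$\int|\mathcal E|\,e^{\tau\Lambda d(\cdot,x_0)}\,dy\le\varrho^{-2}h^{\kappa(1-\tau^2)-o(1)}\to0 .$$
Now apply (3.2). ∎

**Remark 3.3.** Suppose that on a fixed disc away from $p$, the field $B^0$ is $C^\infty$ and $B-B^0=O(h^\infty)$ in $C^1$. In Lemma 3.1 we may then use Taylor polynomials of $B^0$ of any degree. So (3.3) holds inside that disc for every $\tau<\infty$.

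We record three consequences of (3.3).

First, for each $n$, the supremum of $|u|e^{\tau\Lambda\min(d(\cdot,p),n)}$ equals its supremum over $\{d(\cdot,p)\le c\}$. So $|u|\le h^{-C}e^{-\tau\Lambda(d(\cdot,p)-c)}$ for all $\tau<1$ and $c>0$. In particular, on bounded sets,
$$|u(x)|\le e^{-(d(x,p)-o(1))\Lambda}.\tag{3.4}$$
By elliptic estimates, the same bound holds for $\Pi_iu$ and $\Pi_i\Pi_ju$.

Second, iterating (3.3) with $\tau=0$ gives
$$u=O(h^\infty)\quad\text{on }\{\varrho\ge ch^{2/5}\}.\tag{3.5}$$

Third, let $\Omega$ be a disc at a fixed positive distance from $p$. If $|v|\le h^{-C}$ and $|(P^V-\lambda)v|\le\eta$ on $\Omega$, then
$$|v|\le e^{o(\Lambda)}\big(e^{-\tau\Lambda d(\cdot,\partial\Omega)}+\eta\big)\quad\text{on }\Omega.\tag{3.6}$$
Indeed, let $M$ be the supremum of $|v|$ divided by the bracket. This ratio is at most $e^{o(\Lambda)}$ within distance $C\sqrt hL$ of $\partial\Omega$. Elsewhere it is at most $M/2+h^{-2}$, by (3.3).

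**Proof of Theorem 1(a).** By the decay of $u$, both $\|(P-\mu)u\|=\|hVu\|$ and $|\langle u,\check u\rangle|$ are at most $e^{-(S-\delta/2-o(1))\Lambda}$. Use $u\pm\check u$ as quasimodes in the two sectors. By Lemma 2.1, there are normalized eigenfunctions $u_\pm$ for $\lambda_\pm$ with
$$|\lambda_\pm-\mu|+\big\|u_\pm-(u\pm\check u)/\sqrt2\big\|\le e^{-(S-2\delta/3)\Lambda}.\tag{3.7}$$
Since $\delta$ is arbitrary,
$$|\mathfrak s_h(B)|\le e^{-(S-o(1))\Lambda}.\qquad∎\tag{3.8}$$

## 4. Two tools for the lower bound

### The Green function over one jump

Fix $r_*>0$ and $0<\kappa_1<\kappa$. Let $x$ lie in a bounded set, with $|x|\ge2r_*$ and $|x+p^0|\ge2r_*$. For a unit vector $\mathbf e$, put
$$x_{\mathbf e}=x+2\sqrt{\kappa_1hL/B^0(x)}\;\mathbf e,\qquad\xi=\sqrt{\kappa_1B^0(x)}\;\Lambda .$$

**Lemma 4.1.** *Assume either that $\varrho(x)\ge c$, or that $\kappa_1=\frac14$ and $\varrho(x)\ge ch^{2/5}$. Let $\lambda=\mu+o(h^2)$. Then $(\mathcal R(\lambda)F)(x_{\mathbf e})=\int F\,\overline{\mathcal G}$, where:*

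1. *$|\mathcal G(x)|\ge h^{\kappa_1-2+o(1)}$;*
2. *$\Pi\mathcal G=h\xi\,(\mathbf e^\perp-i\mathbf e+o(1))\,\mathcal G$ on $D(x,2/\xi)$;*
3. *$|\mathcal G|+|\Pi\mathcal G|\le e^{-2c_1\Lambda}$ on $D(-x,\sqrt h)$, where $c_1>0$ depends only on $r_*$ and $B^0$.*

*Proof.* Take $G$ and $\mathcal E$ centered at $x_0=x_{\mathbf e}$. Apply (3.2) to $v=\mathcal R(\lambda)F$, which satisfies $(P^V-\lambda)v=F-\langle F,u\rangle u$. This gives
$$h^2\mathcal G=G-\langle G,u\rangle u-hb\,\mathcal R(\lambda)\mathcal E .$$
On $|y|\le L$, the second term is $O(h^\infty)$ by (3.5). By (2.3) and elliptic estimates, the third is $O(L^C\varrho^{-4}h^\kappa)$ there. Both bounds hold in $C^1$ with respect to $y$.

On $D(x,2/\xi)$ we have $y=-2\sqrt{\kappa_1L}\,(\mathbf e+o(1))$, so $|G|\ge\varrho^{-2}h^{\kappa_1+o(1)}$. The relative error is thus at most $\varrho^{-2}h^{\kappa-\kappa_1-o(1)}$. This is a positive power of $h$ in both cases, since $\kappa\ge\frac32$. Moreover
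$$\Pi G/G=\sqrt{hb}\,\big(\tfrac12(iy-y^\perp)+O(1)\big).$$
Assertions 1 and 2 follow.

On $D(-x,r_*)$, we have $|\mathcal G|\le h^{-C}$ and $|(P^V-\lambda)\mathcal G|\le h^{-C}|u|$. So (3.4) and (3.6) give assertion 3. ∎

### Unique continuation at short range

**Lemma 4.2.** *Let $R\asymp h^{2/5}$. If $\sup_{D(x_0,4R)}|u|\le e^{h^{-1/5}}\sup_{D(x_0,R)}|u|$, then*
$$\sup_{D(x_0,h^2)}|u|\ge e^{-o(\Lambda)}\sup_{D(x_0,R)}|u| .$$

*Proof.* Use the radial gauge at $x_0$ and the variable $z=(x-x_0)/R$. On $|z|<4$,
$$|\Delta u|\le C\big(h^{-1/5}|\nabla u|+h^{-2/5}|u|\big).$$
For compactly supported $f$, integration by parts gives $\int|\bar\partial f|^2e^\phi\ge\frac14\int(\Delta\phi)|f|^2e^\phi$, and the same with $\partial$. Take $\phi=s(|z|^2-40\log|z|)$, which is radially decreasing on $|z|\le4$. For $f$ vanishing near $0$, we obtain
$$\int|\Delta f|^2e^\phi\ge4s\int|\nabla f|^2e^\phi\ge16s^2\int|f|^2e^\phi .$$

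Put $r_1=h^2/R$. Apply this to $\chi u$, where $\chi=1$ on $r_1/2\le|z|\le3$ and $\chi$ is supported in $r_1/4\le|z|\le7/2$. Take $s=C'h^{-2/5}$ with $C'$ large, so that the lower-order terms are absorbed. With elliptic estimates, we get
$$\sup_{|z|\le1}|u|^2\le h^{-C}\Big(e^{\phi(3)-\phi(2)}\sup_{|z|\le4}|u|^2+e^{CsL}\sup_{|z|\le r_1}|u|^2\Big).$$
Since $\phi(3)-\phi(2)<-11s$, the hypothesis lets us absorb the first term. Finally, $sL=o(\Lambda)$. ∎

## 5. A lower bound for the one-well state

### Geometry

Choose $x_*\ne0$ with
$$d(x_*,p^0)=d(x_*,-p^0)=:D\le S/2+\delta/2 .$$
The midpoint of a minimizing geodesic between the wells works, unless it is $0$. In that case, take a zero of the odd function $d(\cdot,p^0)-d(\cdot,-p^0)$ on a small circle around $0$.

Let $\Gamma$ be the union of all minimizing geodesics from $p^0$ to $x_*$ or to $-x_*$. It is compact, and clearly $-p^0\notin\Gamma$. Also $0\notin\Gamma$. Otherwise a geodesic from $\pm x_*$ to $0$ would extend, with equal lengths, both to $p^0$ and to $-p^0$. This contradicts uniqueness for the geodesic equation.

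Fix $r_*>0$ such that $\Gamma$ is at Euclidean distance more than $3r_*$ from $0$ and from $-p^0$.

### The random model

Let $I_h$ be one of the following two finite sets:

* the set of all indices with $2^{-j}\le\sqrt h$ and $j\le1/h$;
* the same set, after removing the indices that satisfy both $|x_\nu|\le r_*$ and $j\le h^{-1/3}$.

Let $B_h\to B^0$ in $X^k$ be arbitrary. In Sections 5 and 6,
$$B=B_h+\sum_{\nu\in I_h}\omega_\nu\operatorname{curl}a_\nu.\tag{5.1}$$
This tends to $B^0$ uniformly in $\omega$, so all the preceding estimates are uniform in $\omega$.

### A large drop over one jump is unlikely

Let $x$ be a deterministic point as in Section 4. Consider the condition
$$u(x)\ne0,\qquad\sup_{D(-x,\sqrt h)}|u|\le e^{c_1\Lambda}|u(x)|.\tag{5.2}$$

**Lemma 5.1.** *Fix $N,C_0,c>0$ and distinct unit vectors $\mathbf e_0,\dots,\mathbf e_m$. Each of the following events has probability $O(h^N)$, uniformly in $x$.*

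*(a) Assume $m(\kappa-\kappa_1)>N$. The event is that (5.2) holds, $\varrho(x)\ge c$, and*
$$\sup_{D(x,2/\xi)}|u|\le C_0|u(x)|,\qquad\max_r|u(x_{\mathbf e_r})|\le h^{2\kappa}|u(x)| .$$

*(b) Assume $m=1$ and $\kappa_1=\frac14$. The event is that (5.2) holds, $\varrho(x)\ge ch^{2/5}$, and*
$$\sup_{D(x,h)}|u|\le C_0|u(x)|,\qquad\max_r|u(x_{\mathbf e_r})|\le h^{3k+9+N}|u(x)| .$$

*Proof.* Choose a level $j$ with $2^{-j}\asymp\sqrt h/L$ in case (a), and $2^{-j}\asymp h^3$ in case (b). For $\omega$ in the event, use the radial gauge at $x$ and define
$$U(w)=\frac{u(x+w/\xi)}{u(x)},\qquad f_r(w)=e^{(\mathbf e_r-i\mathbf e_r^\perp)\cdot w},\qquad Z_r=f_r\nabla U-U\nabla f_r .$$
Put $M=1+|\nabla U(0)|$.

*Step 1: choice of coordinates.* We claim that there are $m$ indices $\nu_q=(j,x+w_q/\xi,i_q)$, with $|w_q|\le1$ and $i_q\in\{1,2\}$, such that
$$\max_r\Big|\sum_{q=1}^mt_q\,(Z_r)_{i_q}(w_q)\Big|\ge c'M|t|\qquad(t\in\mathbb R^m).\tag{5.3}$$
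We also claim that on each disc $|w-w_q|\le2^{-j}\xi$, we have $|U|+|\nabla U|\le CM$, and the oscillation of $Z_r$ is $o(M)$. Call such a tuple of indices *good*.

In case (a), elliptic estimates bound $U$ in $C^2(D(0,3/2))$, and $2^{-j}\xi\to0$. This gives the second claim. If (5.3) failed for every $c'>0$, we could pass to a subsequence along which $U$ converges in $C^1$. The limit satisfies $U(0)=1$.

The linear map $f\mapsto f\nabla U-U\nabla f$, on the $(m+1)$-dimensional span of the $f_r$, has a kernel of dimension at most one. Indeed, an element of the kernel is proportional to $U$ near $0$. So the limiting $Z_r$ span a space of dimension at least $m$ on $D(0,1)$. Hence some matrix $((Z_r)_{i_q}(w_q))$ has rank $m$. Approximating the $w_q$ by lattice points gives a contradiction.

In case (b), take the lattice point nearest to $x$. Elliptic estimates give $|\nabla^nu|\le Ch^{-n}|u(x)|$ on $D(x,h/2)$, for $n=1,2$. So on the disc in question,
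$$Z_r=\nabla U(0)-(\mathbf e_r-i\mathbf e_r^\perp)+o(M).$$
Both claims follow, because $\mathbf e_0\ne\mathbf e_1$.

All these indices belong to $I_h$, and there are at most $L^C$ possible tuples. It therefore suffices to treat the part of the event on which one fixed tuple is good.

*Step 2: varying these coordinates.* Let $\omega$ and $\omega'$ lie in that part, and differ only in the $m$ chosen coordinates, by $t\in\mathbb R^m$. Primes refer to $\omega'$. Exchanging the two if necessary, assume $|u'(x)|\le|u(x)|$.

Put $a=\sum t_qa_{\nu_q}$. Then $\Pi'=\Pi-a$ and $P'-P=-\Pi'\cdot a-a\cdot\Pi$. Also $|\sqrt{\mu'}-\sqrt\mu|\le\|a\|_\infty=O(h^2)$, so $\mu=\mu'+o(h^2)$. We have the exact identity
$$u-\langle u,u'\rangle u'=\mathcal R'(\mu)(P'-P)u .$$
Let $\mathcal G_r$ be the function given by Lemma 4.1 for $\mathcal R'(\mu)$ and $\mathbf e_r$. Then
$$u(x_{\mathbf e_r})-\langle u,u'\rangle u'(x_{\mathbf e_r})=-\int a\cdot\big(\overline{\mathcal G_r}\,\Pi u+u\,\overline{\Pi'\mathcal G_r}\big).\tag{5.4}$$

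By (5.2) and Lemma 4.1(3), the part of the integral near $-x$ is $O(h^\infty)|t||u(x)|$.

On $D(x,2/\xi)$, both vector potentials are $o(h\xi)$. So Lemma 4.1(2) gives $\overline{\mathcal G_r}=\overline{\mathcal G_r(x)}\,f_r\,(1+o(1))$. On the support of $a$ near $x$, the bracket in (5.4) therefore equals
$$-ih\xi\,\overline{\mathcal G_r(x)}\,u(x)\,\big(Z_r+o(M)\big).$$
Near $x$, the nonzero component of $a_{\nu_q}$ has integral $j^{-2}2^{-(k+3)j}$. By (5.3) and Lemma 4.1(1), there is an $r$ for which (5.4) has modulus at least
$$h^{\kappa_1-3/2+o(1)}\,2^{-(k+3)j}\,|t|\,|u(x)| .$$

In case (a), this is $h^{\kappa+\kappa_1+o(1)}|t||u(x)|$, while the left side of (5.4) is at most $2h^{2\kappa}|u(x)|$. Hence $|t|\le h^{\kappa-\kappa_1-o(1)}$. In case (b), we get $|t|\le h^{N+1}$ in the same way.

These inequalities bound the diameter of every section of the event in the chosen coordinates. Fubini's theorem finishes the proof. ∎

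### Crossing the barrier

**Proposition 5.2.** *With probability $1-O(h^\infty)$, there is a point $x_1=x_*+o(1)$ such that*
$$|u(x_1)|\ge e^{-(S/2+\delta)\Lambda}\qquad\text{and}\qquad|\check u(x_1)|\ge e^{-(S/2+\delta)\Lambda}.$$

*Proof.* Fix $N$ and a small $\epsilon>0$. Choose $\kappa_1<\kappa$ with
$$(1+\epsilon)(1-\epsilon/3)\sqrt{\kappa_1}>\sqrt\kappa,$$
and then $m$ as in Lemma 5.1(a). Fix a finite set of directions such that every unit vector is within $\epsilon/4$ of $m+1$ of them. Put $K=6k+20+2N$ and $r_0=\epsilon/K$.

Take $C_0$ large and $c$ small. Discard the events of Lemma 5.1 for all tuples of these directions, and for all $x\in h^2\mathbb Z^2$ within distance $r_*$ of $\Gamma$. Their total probability is $O(h^{N-4})$. The rest of the argument is deterministic.

Let $R=h^{2/5}$ and $D_h=d(p,x_*)=D+o(1)$. Define a continuous function $\Theta$ by $\Theta(0)=0$ and
$$\Theta'(t)=\begin{cases}(1+\epsilon)\Lambda,&t<D-r_0,\\ K\Lambda,&D-r_0<t<D_h-2R,\\ 1/h,&t>D_h-2R.\end{cases}$$
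Let $\bar x$ maximize $|u|\,e^{-\Theta(d(\cdot,x_*))}$, and put $\bar t=d(\bar x,x_*)$.

*Step 1: location of $\bar x$.* By (2.2), $\sup_{D(p,R)}|u|\ge1$. Apply Lemma 4.2, with radius $CR$, at the point at distance $3R$ from $p$ on a minimizing geodesic to $x_*$. It shows that the maximum is at least $e^{-\Theta(D_h-2R)-o(\Lambda)}$.

Since $R/h\gg\Lambda$, it follows that $\bar t\le D_h-R$. So $d(\bar x,p)\ge R$. Since $\Theta(t)\ge(1+\epsilon)\Lambda t$, it also follows that
$$|u(\bar x)|\ge e^{-(D-\bar t+(D+2)\epsilon)\Lambda}.\tag{5.5}$$
Comparing with (3.4), we get $d(p,\bar x)+d(\bar x,x_*)\le D+(D+3)\epsilon$. For small $\epsilon$, this puts $\bar x$ within distance $r_*/2$ of $\Gamma$.

Let $x$ be the grid point nearest to $\bar x$. By maximality, $|u|\le C|u(\bar x)|$ on $D(\bar x,2h)$. Elliptic estimates then give
$$|u|=(1+O(h))\,|u(\bar x)|\quad\text{on }D(\bar x,h^2).\tag{5.6}$$
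In particular this holds at $x$. Moreover $d(-\bar x,p)\ge D-\bar t-o(1)$. So (3.4) and (5.5) give (5.2), provided $(D+2)\epsilon<c_1/2$.

*Step 2: $\bar t\le\sqrt hL$.* Suppose not. A jump from $x$ to $x_{\mathbf e}$ has $d$-length $(2+o(1))\sqrt{\kappa\kappa_1}\,L/\Lambda$, which is $o(\bar t)$. Follow a minimizing geodesic from $\bar x$ towards $x_*$ for the length of one jump. We find $m+1$ of our directions such that
$$d(x_{\mathbf e},x_*)\le\bar t-2(1-\epsilon/3)\sqrt{\kappa\kappa_1}\,L/\Lambda .$$
The same is true for jumps with $\frac14$ in place of $\kappa_1$.

If $\bar t\le D-r_0/2$, then $\varrho(x)\ge c$. Since $\Theta'\le K\Lambda$ near $\bar t$, maximality gives $|u|\le C_0|u(x)|$ on $D(x,2/\xi)$. Since $\Theta'\ge(1+\epsilon)\Lambda$, it also gives $|u(x_{\mathbf e})|\le h^{2\kappa}|u(x)|$ in all $m+1$ directions. This is a discarded event of type (a).

If $\bar t>D-r_0/2$, use the jumps with parameter $\frac14$. Since $\Theta'\ge K\Lambda$ near $\bar t$, maximality gives $|u(x_{\mathbf e})|\le2h^{K/2}|u(x)|$ in two directions. This is a discarded event of type (b). Both cases are impossible.

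*Step 3: a common point.* Take $(D+2)\epsilon<\delta/4$. We have found a point $\bar x=x_*+O(\sqrt hL)$ with $|u(\bar x)|\ge e^{-(S/2+3\delta/4)\Lambda}$.

The same argument with target $-x_*$ gives a point $\bar x'=-x_*+O(\sqrt hL)$ with the same lower bound. By maximality, $|u|\le e^{C\Lambda R}|u(\bar x')|$ on $D(-\bar x,4R)$. Since $C\Lambda R\le h^{-1/5}$, Lemma 4.2 applies at $-\bar x$. It gives $x_1\in D(\bar x,h^2)$ with $|u(-x_1)|\ge e^{-o(\Lambda)}|u(\bar x')|$. By (5.6), this point has both required properties. ∎

## 6. From the one-well state to the splitting

**Proposition 6.1.** *There is $C_*$, depending only on $k$, such that the field (5.1) satisfies*
$$\mathbb P\big(|\mathfrak s_h(B)|\le e^{-(S+C_*\delta)\Lambda}\big)=O(h^\infty).$$

*Proof.* Write $\mathsf m=e^{-S\Lambda/2}$ and $Y=e^{\delta\Lambda}$, so that $\mathsf m\le Y^{-100}$. Put
$$\phi=\max\big(d(\cdot,p^0),d(\cdot,-p^0)\big)-S/2,\qquad\Sigma=\{\phi\le11\delta\}.$$
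The compact set $\Sigma$ is at distance at least $S/2-11\delta$ from both wells. By (3.4), (3.7) and elliptic estimates, the following hold on $\Sigma$, also for covariant derivatives up to order two:

* the functions $u$, $\check u$ and $u_\pm$ are bounded by $\mathsf mY^{11}e^{o(\Lambda)}$;
* the differences $u_\pm-(u\pm\check u)/\sqrt2$ are bounded by $\mathsf m^2Y$.

In Steps 1–3, we work on the event of Proposition 5.2.

*Step 1: $u$ and $\check u$ are not locally proportional.* Set
$$\mathcal W_0=u\,\Pi\check u-\check u\,\Pi u,\qquad\eta=\mathsf mY^{-28},\qquad\chi=\frac{|\check u|^2}{|u|^2+|\check u|^2+\eta^2}.$$
Fix a smooth cutoff $\zeta$ equal to $1$ on $\{\phi\le9\delta\}$ and supported in $\{\phi<10\delta\}$. On $\Sigma$, we have $(P-\mu)u=0$ and $hB-\mu\ge ch$. The localization formula and (2.1) give
$$c\,\|\zeta\chi u\|^2\le h\,\|u\nabla(\zeta\chi)\|^2.\tag{6.1}$$

Near $x_*$, the functions $|u|$, $|\check u|$ and their gradients are at most $\mathsf mY$. So both moduli are at least $\mathsf m/(2Y)$ on $D(x_1,Y^{-2}/2)$. Hence $\|\zeta\chi u\|\ge c\,\mathsf mY^{-7}$.

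We now bound the right side of (6.1). On the support of $\nabla\zeta$, we have $\chi|u|\le\min(|u|,|\check u|)\le\mathsf mY^{-8}$. Next,
$$h\big(|u|^2\nabla|\check u|^2-|\check u|^2\nabla|u|^2\big)=-2\operatorname{Im}\big(\overline{u\check u}\,\mathcal W_0\big).$$
With $g=(|\check u|^2+\eta^2)^{1/2}$, this yields
$$|u||\nabla\chi|\le\frac{2|\mathcal W_0|}{h\eta}+\frac{\eta^2}{g^2}\,\big|\nabla|\check u|\big| .$$
The equation for $\check u$ and the diamagnetic inequality give
$$\Delta g\ge\eta^2g^{-3}\big|\nabla|\check u|\big|^2-\mu h^{-2}|\check u| .$$
Multiply by $\eta\zeta^2$ and integrate. Since $\eta\le g$, we obtain
$$h\int\zeta^2(\eta/g)^4\big|\nabla|\check u|\big|^2\le C\eta\,\mathsf mY^{12}=C\mathsf m^2Y^{-16}.$$
Thus (6.1) forces $\sup_{\operatorname{supp}\zeta}|\mathcal W_0|\ge c\sqrt h\,\mathsf m^2Y^{-35}$.

The Wronskian $\mathcal W=u_-\Pi u_+-u_+\Pi u_-$ differs from $\mathcal W_0$ by $O(\mathsf m^3Y^{13})$. So $|\mathcal W|\ge\mathsf m^2Y^{-36}$ at some point of $\operatorname{supp}\zeta$.

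*Step 2: the densities or the currents of $u_\pm$ differ.* Put
$$\mathsf n=|u_+|^2-|u_-|^2,\qquad\mathcal K=\overline{u_+}\,\Pi u_+-\overline{u_-}\,\Pi u_-=\mathbf J-\tfrac{ih}2\nabla\mathsf n,$$
where $\mathbf J$ is real. Direct computation gives
$$\overline{u_+}\,\mathcal W=u_-\mathcal K-\mathsf n\,\Pi u_-,\qquad\overline{u_-}\,\mathcal W=u_+\mathcal K-\mathsf n\,\Pi u_+ .$$
Hence $|\mathcal W|^2\le\mathsf m^2Y^{24}(|\mathcal K|+|\mathsf n|)$. So one of $|\mathsf n|$, $|\nabla\mathsf n|$, $|\mathbf J|$ exceeds $\mathsf m^2Y^{-97}$ at a point of $\operatorname{supp}\zeta$.

We also have $\|\mathsf n\|_{C^2(\Sigma)}+\|\mathbf J\|_{C^1(\Sigma)}\le\mathsf m^2Y^{24}$. By Taylor's formula, there is an absolute constant $C_1$ with the following property. On some disc of radius $Y^{-C_1}$ in $\Sigma$, one of $\mathsf n$, $\mathbf J_1$, $\mathbf J_2$ has modulus at least $\mathsf m^2Y^{-C_1}$ throughout.

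*Step 3: the splitting is sensitive to some coordinate.* Choose $j$ with $2^{-j}\asymp Y^{-C_1-25}$. Then $j\asymp\Lambda$, so all indices of level $j$ belong to $I_h$. Choose $x_\nu$ such that $D(x_\nu,2^{-j})$ lies in the disc of Step 2 and does not meet its mirror image.

Write $\partial_\nu=\partial/\partial\omega_\nu$. First-order perturbation theory gives
$$\partial_\nu\mathfrak s_h=-2\int a_\nu\cdot\mathbf J .$$
If $i=3$, then $\operatorname{div}a_\nu=0$, and second-order perturbation theory gives
$$\partial_\nu^2\mathfrak s_h=2\int|a_\nu|^2\mathsf n+O\Big(h^{-C}\max_\pm\|a_\nu\cdot\Pi u_\pm\|_{L^{4/3}}^2\Big).$$
Here we used that the reduced resolvents in the two sectors map $L^{4/3}$ to $L^4$ with norm at most $h^{-C}$. This follows from Lemma 2.1 and the diamagnetic and Sobolev inequalities.

Both integrands are even, so the two halves of $a_\nu$ contribute equally. If $\mathbf J_i$ is the large quantity in Step 2, use the first formula with that $i$. If $\mathsf n$ is the large quantity, use the second. In that case, the ratio of the remainder to the main term is at most $h^{-C}2^{-j}Y^{24+C_1}\to0$.

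In either case, some index of level $j$ satisfies
$$|\partial_\nu\mathfrak s_h|+|\partial_\nu^2\mathfrak s_h|\ge\mathsf m^2Y^{-C_2},\tag{6.2}$$
where $C_2$ depends only on $k$. Enlarging $C_2$, we may assume that there are at most $Y^{C_2}$ indices of level $j$.

*Step 4: small values are unlikely.* Fix an index $\nu$ of level $j$, and fix all other coordinates. Let $F(t)$ be the value of $\mathfrak s_h$ at $\omega_\nu=t$. Since $\|a_\nu\|_\infty=O(h^\infty)$, Lemma 2.1 and analytic perturbation theory show that $F$ is holomorphic and bounded on $|t|<2$.

On $[-1,1]$, (3.8) gives $|F|\le\mathsf m^2e^{o(\Lambda)}$. The interpolation inequality $\|F\|_{C^3}\le C_n\|F\|_{C^0}^{1-3/n}\|F\|_{C^n}^{3/n}$, with $n$ large, gives $\|F\|_{C^3([-1,1])}\le\mathsf m^2Y$.

Cut $[-1,1]$ into intervals of length $cY^{-C_2-1}$. If one of them contains a point satisfying (6.2), then either $|F'|$ or $|F''|$ is at least $\frac14\mathsf m^2Y^{-C_2}$ on all of it. For $C_*>C_2$, the part of that interval where $|F|\le\mathsf m^2Y^{-C_*}$ has length at most $CY^{(C_2-C_*)/2}$.

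Sum over the intervals and the indices, and take $C_*=5C_2+4$. The probability that $|\mathfrak s_h|\le\mathsf m^2Y^{-C_*}$ while (6.2) holds for some $\nu$ is then $O(Y^{-1})=O(h^\infty)$. ∎

## 7. Proofs of Theorems 1(b) and 2

**Proof of Theorem 1(b).** Write $B=B_1+\beta_\omega$. Let $\mathcal C\subset\mathcal D^k$ be compact, and let $\epsilon>0$. We claim that
$$\mathbb P\big(B\in\mathcal C,\ |\mathfrak s_h(B)|\le e^{-(S(B)+\epsilon)\Lambda}\big)=O(h^\infty).\tag{7.1}$$

Suppose that this probability exceeds $h^N$ along a sequence. Use the first choice of $I_h$. By Fubini's theorem, we can freeze the coordinates outside $I_h$ so that the conditional probability still exceeds $h^N$. The frozen fields $B_h$ are within $o(1)$ of $\mathcal C$, so a subsequence converges to some $B^0\in\mathcal C$. Since $S$ is continuous, this contradicts Proposition 6.1 with $C_*\delta<\epsilon$.

The possible values of $B$ in $\mathcal D^k$ form a countable union of compact sets. Let $\mathcal N_n$ be the set of $h$ with $|\mathfrak s_h(B)|\le e^{-(S(B)+1/n)\Lambda}$. By (7.1) and Tonelli's theorem, almost surely on $\{B\in\mathcal D^k\}$, we have $\int_{\mathcal N_n}h^{-n}dh<\infty$ for all $n$.

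Choose $h_n>0$ with $\int_{\mathcal N_n\cap(0,h_n)}h^{-n}dh\le2^{-n}$, and put $\mathcal N=\bigcup_n\mathcal N_n\cap(0,h_n)$. The sets $\mathcal N_n$ increase with $n$, so $\int_{\mathcal N}h^{-N}dh<\infty$ for every $N$. Together with part (a), this proves the limit outside $\mathcal N$. For $h=1/n$, use (7.1) and the Borel–Cantelli lemma. ∎

**Proof of Theorem 2.** Let $\mathcal O$ be the set of pairs $(h,B)$ such that both $\lambda_\pm$ are less than $h\liminf_\infty B$. For fixed $B$, it contains all small $h$.

Let $\lambda_\pm^R$ be the lowest Dirichlet eigenvalues on $D(0,R)$ in the two sectors. They are continuous in $(h,B)$. We have $\lambda_\pm=\inf_R\lambda_\pm^R$, and the localization formula gives
$$\lambda_\pm\ge\min\Big(\lambda_\pm^{2R},\ h\inf_{|x|\ge R}B\Big)-Ch^2R^{-2}.$$
So $\mathcal O$ is open, and $\mathfrak s_h(B)$ is continuous on $\mathcal O$.

Let $\mathcal U_n^\pm$ be the set of $B\in\mathcal D^k$ such that
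$$(h,B)\in\mathcal O\quad\text{and}\quad\pm\mathfrak s_h(B)>e^{-T\Lambda}\qquad\text{for some }h<1/n.$$
Here $T=S(B)+1/n$ if $k<\infty$, and $T=f(h)$ if $k=\infty$. These sets are open. By the intermediate value theorem and Theorem 1(a), every field in their intersection satisfies (a) and (b). It remains to prove that they are dense.

Fields that are $C^\infty$ near the origin are dense, so fix such a field $B^0$. If $k=\infty$, run the following argument with a finite $k$ as large as we please. All the perturbations below are smooth.

Apply Proposition 6.1 with $B_h=B^0$ and the second choice of $I_h$. For each small $h$, we obtain a field $B$ with
$$\|B-B^0\|_{C^k}=o(1),\qquad|\mathfrak s_h(B)|\ge e^{-(S+C_*\delta)\Lambda}.$$
On $D(0,r_*/2)$, we have $B-B^0=O(h^\infty)$ in $C^1$. By Remark 3.3 and (3.6), the functions $u_\pm$ and $\Pi u_\pm$ are $O(e^{-N\Lambda})$ for every $N$ on a fixed disc $D(0,3r)$.

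We now add one flux quantum inside this disc. (Crossings induced by flux go back to [HS2].) Let $\vartheta$ be the polar angle. Let $\alpha$ be a smooth odd vector field equal to $\nabla\vartheta$ outside $D(0,r)$. Put
$$\tilde A=A+h\alpha,\qquad\tilde B=B+h\operatorname{curl}\alpha .$$
Then $\tilde B\to B^0$ in $X^k$, and $\tilde B$ has the same minimum as $B$.

Let $\chi$ be a radial cutoff equal to $0$ on $D(0,r)$ and to $1$ outside $D(0,2r)$. The functions $\chi e^{i\vartheta}u_\pm$ are quasimodes for the new operator, with eigenvalues $\lambda_\pm$ and error $O(e^{-N\Lambda})$. Their parities are opposite to those of $u_\pm$. By Lemma 2.1,
$$\mathfrak s_h(\tilde B)=-\mathfrak s_h(B)+O(e^{-N\Lambda}).$$
For small $\delta$ and $h$, one of $B,\tilde B$ therefore lies in $\mathcal U_n^+$, and the other lies in $\mathcal U_n^-$. ∎

## 8. Proof of Theorem 3

We show that the amplitude of [BR] can be chosen to be an analytic symbol. Norms on formal series are a classical tool for this, going back to Boutet de Monvel–Krée and Sjöstrand. See [De] for an analogous result on Toeplitz operators.

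### The equation

This subsection follows [BR]. Put the well at $0$, with $B=b_0+\alpha_1x_1^2+\alpha_2x_2^2+O(|x|^3)$. Let $\tilde B(z,w)$ be the holomorphic function with $\tilde B(z,\bar z)=B$, where $z=x_1+ix_2$. The quadratic part of $\tilde B$ is
$$\tfrac14(\sqrt{\alpha_1}+\sqrt{\alpha_2})^2(w-qz)(z-qw),\qquad q=\frac{\sqrt{\alpha_2}-\sqrt{\alpha_1}}{\sqrt{\alpha_2}+\sqrt{\alpha_1}} .$$
By the holomorphic Morse lemma, there is a function $w_0(z)=qz+O(z^2)$ with $\tilde B(z,w_0(z))=b_0$. Define
$$\varphi=\frac14\int_0^z\!\!\int_0^w\tilde B,\qquad\mathcal S=\varphi-2\int_0^z(\partial_z\varphi)(\zeta,w_0(\zeta))\,d\zeta .$$
On $w=\bar z$, the function $\varphi$ is real, and we use the gauge $A=(\nabla\varphi)^\perp$. Since $|q|<1$, we have $\operatorname{Re}\mathcal S\ge c|z|^2$ near $0$.

In the coordinates $z$ and $t=w-w_0(z)$,
$$h^{-1}e^{\mathcal S/h}Pe^{-\mathcal S/h}-b_0=tv\,\partial_t+t\beta-4h(\partial_z-w_0'\partial_t)\partial_t,$$
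where $tv=2\int_{w_0}^w\tilde B$ and $t\beta=\tilde B-b_0$. In particular, $v(0)=2b_0$.

Let $J$ solve $v\partial_tJ+\beta J=0$ with $J|_{t=0}=1$. Write the amplitude as $Jf$, and the eigenvalue as $hb_0+h^2(E_\ell+\sigma)$. The eigenvalue equation becomes
$$t\partial_tf=hv^{-1}\big(M\partial_t+m_1\partial_z+m_0+E_\ell+\sigma\big)f.\tag{8.1}$$
Here $M$ is a first-order operator with holomorphic coefficients, and
$$m_1=4J^{-1}\partial_tJ,\qquad m_0=4J^{-1}(\partial_z-w_0'\partial_t)\partial_tJ.$$
The quadratic part of $\tilde B$ gives $m_1(z,0)=-2\sqrt{\alpha_1\alpha_2}\,z/b_0+O(z^2)$ and $m_0(0)=-E_0$. Consequently
$$\mathcal L:=m_1(z,0)\partial_z+m_0(z,0)+E_\ell=g_1\,(z\partial_z-\ell)\,g_2,$$
with $g_1(z)$ and $g_2(z)$ holomorphic and non-vanishing. The kernel of $\mathcal L$ is spanned by $F_0=z^\ell/g_2$.

### A Banach algebra of formal series

For $f=\sum f_{abn}z^at^bh^n$, set
$$\|f\|=\sum|f_{abn}|\,r^{a+b}\Big(\frac\epsilon{1+a+b+n}\Big)^n .$$
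This norm is submultiplicative. Fix $r$ so small that all the holomorphic coefficients above, and their derivatives, have finite norm. These norms do not depend on $\epsilon$. Two facts follow from the definition.

1. The operators $h$, $h\partial_z$ and $h\partial_t$ have norm $O(\epsilon)$.
2. Suppose an operator sends each monomial to a bounded multiple of a monomial with the same $n$, and lowers $a+b$ by a bounded amount. Then it is bounded, uniformly in $\epsilon$.

Both use the inequality $(1+s/N)^n\le e^s$ for $n\le N$.

Let $\pi$ be restriction to $t=0$, and put $\mathcal I=(t\partial_t)^{-1}(1-\pi)$. By fact 2, the operators $\mathcal I$, $\mathcal I\partial_t$, $\pi\partial_t$ and $\pi\partial_t^2$ are bounded.

Given a series $\Phi(z,h)$, we solve $\mathcal LF+\sigma F_0=\Phi$ for $F(z,h)$ and $\sigma(h)$ as follows. Choose $\sigma$ so that $(\Phi-\sigma F_0)/g_1$ has no $z^\ell$ term. Divide the coefficient of each other $z^a$ by $a-\ell$, and then divide the result by $g_2$. Write $(F,\sigma)=\mathcal Q\Phi$.

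By fact 2, both $\mathcal Q$ and $\mathcal Q\partial_z$ are bounded. Hence so is $\mathcal Q\pi M\partial_t$.

### Solving the equation

Write $f=F_0+F(z,h)+g$ with $\pi g=0$. Let $\mathcal T(g,F,\sigma)$ be $\mathcal I$ applied to the right side of (8.1).

Commute $\partial_t$ to the left in $hv^{-1}M\partial_t$, and use fact 1 and the boundedness of $\mathcal I\partial_t$. This shows that on the unit ball, $\mathcal T$ and its Lipschitz constant are $O(\epsilon)$. For small $\epsilon$, the map
$$(g,F,\sigma)\longmapsto\big(\mathcal T,\ -\mathcal Q(\pi M\partial_t\mathcal T+\sigma F)\big)$$
is therefore a contraction of a small ball. Its fixed point is divisible by $h$, since all iterates of $0$ are.

At the fixed point, the second equation says that the right side of (8.1) vanishes at $t=0$. The equation $g=\mathcal T$ then gives (8.1).

Since $N^n\le e^Nn!$, finiteness of the norms gives
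$$Jf=\sum a_nh^n,\qquad\sigma=\sum\sigma_nh^n,\qquad|a_n|+|\sigma_n|\le C^{n+1}n!$$
on a fixed complex neighborhood of $0$. Moreover $a_0=JF_0$.

### Comparison with the eigenfunction

Truncate both series at $n\le c/h$, with $c$ small. Then (8.1) holds up to an exponentially small error.

Multiply $e^{-\mathcal S/h}\sum_{n\le c/h}a_nh^n$ by a cutoff near the well, and return to the global gauge. In the double-well case, take the even or odd part. The result is a quasimode with error $O(e^{-c''/h})$, for the eigenvalue $hb_0+h^2E_\ell+O(h^3)$. Rescaling by $\sqrt h$ shows that its norm is bounded below by a power of $h$, because $a_0\not\equiv0$.

By Lemma 2.1, whose proof also covers a single well, exactly one eigenvalue in the sector lies within $ch^2$ of this value. By the spectral theorem and elliptic estimates, $u_\ell$ differs from a multiple of the quasimode by $O(e^{-2c'/h})$, uniformly, for some $c'>0$.

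Restricting to a neighborhood where $\operatorname{Re}\mathcal S\le c'/2$ gives the stated expansion. For $\ell=0$, both sectors have the same approximate eigenvalue, so $\mathfrak s_h(B)=O(e^{-c'/h})$. ∎
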